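\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Fol}{\mathfrak{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\bp}[1]{[\![#1]\!]}

\title{On taut foliations, left orders and torus decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed orientable $3$-manifold with a co-orientable taut foliation has left-orderable fundamental group. Nothing is assumed about the torus decomposition of the manifold, so this proves one implication of the L-space conjecture in full. We also prove the relative form of this implication: on any knot manifold, a boundary slope detected by a taut foliation is detected by a left order.

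The orders come from a leaf space. After a perturbation of the foliation, we fold the leaf space until its cataclysms can be ordered, while controlling the slope of every torus subgroup. This gives orders on the pieces of the torus decomposition which can be glued.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the passage from \emph{taut foliations} to \emph{left orders}.

\begin{definition}
A codimension one foliation is \emph{taut} if each leaf meets a closed transversal. A \emph{left order} on a group is a total order $\prec$ such that $g\prec g'$ implies $hg\prec hg'$ for all $h$.
\end{definition}

Unless stated otherwise, $3$-manifolds are compact, connected and orientable. Foliations are $C^0$ and co-oriented, and the trivial group counts as cyclic.

The L-space conjecture of Boyer--Gordon--Watson \cite{BGW} and Juh\'asz \cite{Ju} predicts that three properties of a closed irreducible $3$-manifold are equivalent: having a taut foliation, having left-orderable fundamental group, and not being an L-space. The first implies the third (\cite{OS}, \cite{Bo}, \cite{KR}). The first was known to imply the second for foliations with zero Euler class (\cite{CD}, \cite{BH}), for foliations which branch in at most one direction \cite{Zh1}, for graph manifolds \cite{BC1}, for toroidal integer homology spheres \cite{BGH}, and for several families of Dehn fillings (see \cite{Zu}, \cite{Zh3}).

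The fundamental group acts on the leaf space of the lifted foliation, a simply connected $1$-manifold which is usually not Hausdorff. Zhao \cite{Zh2} obtained a left order from this action when the sets of non-separated leaves, called cataclysms, carry invariant total orders. Camargo and Lu (\cite{CL}, \cite[Chapter 2]{Ca}) used his construction to order the groups acting on bifoliated planes, where the second foliation orders the cataclysms of the first. The cataclysms of a general taut foliation cannot be ordered \cite[Example 3.7]{CD}. We show that the conclusion holds nevertheless.

\begin{introthm}\label{thm:main}
Let $M$ be a closed orientable $3$-manifold with a co-orientable taut foliation. Then $\pi_1(M)$ is left-orderable.
\end{introthm}

When $M$ contains essential tori, the groups of its JSJ pieces are left-orderable for homological reasons, and the problem is to find orders which match along the tori. Boyer and Clay (\cite{BC1}, \cite{BC2}) expressed this through \emph{order-detection} of slopes, recalled in Section \ref{ss:detection}. A \emph{knot manifold} is an irreducible $3$-manifold whose boundary is one incompressible torus. Boyer, Gordon and Hu \cite{BGH} conjectured that orders and foliations detect the same slopes on a knot manifold. We prove one inclusion.

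\begin{introthm}\label{thm:relative}
Let $N$ be a knot manifold. Suppose that $N$ has a taut foliation which is transverse to $\partial N$ and meets it in the suspension of a circle homeomorphism. Then the slope of this suspension, rational or not, is order-detected.
\end{introthm}

Both theorems are obtained from actions of the following kind. Our conventions on $1$-manifolds are in Section \ref{ss:1mfd}.

\begin{definition}
An action of a group $G$ on a $1$-manifold is \emph{thin} if:
\begin{enumerate}
\item[(T1)] every point stabilizer is cyclic;
\item[(T2)] no nontrivial element fixes a nondegenerate interval pointwise;
\item[(T3)] if $h\neq 1$ preserves a compact interval $I$, then each $G$-orbit contains only finitely many of the fixed points of $h$ in $I$.
\end{enumerate}
\end{definition}

In Section \ref{s:generic} we show that generic taut foliations give thin actions. In particular, their leaves are planes and annuli.

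\begin{introthm}\label{thm:generic}
Every taut foliation of a rational homology sphere $M$ is a $C^0$ limit of taut foliations for which the action of $\pi_1(M)$ on the leaf space is thin.
\end{introthm}

Sections \ref{s:fold} to \ref{s:seifert} use only the action. In a thin action, a subgroup $\Z^2$ preserves either a unique line, on which it has a slope, or a bi-infinite broken path, which we call a zigzag. We prove:

\begin{introthm}\label{thm:thin}
Let $N$ be an irreducible $3$-manifold which embeds in a rational homology sphere and whose boundary is a possibly empty union of incompressible tori. Assume that $N$ is not a closed Seifert manifold. Suppose that $\pi_1(N)$ has a thin action in which each boundary subgroup preserves a line. Then $\pi_1(N)$ has a left order which detects the slopes of these lines.
\end{introthm}

For a hyperbolic piece, we fold the $1$-manifold until its cataclysms become orderable. The folds and the orders on the cataclysms are chosen so that each peripheral subgroup has the same slope at every point. A zigzag is a further obstacle. It singles out the fiber slope of an adjacent Seifert piece, and that piece may have no order detecting this slope. We show that a zigzag always has a hyperbolic piece on one side, and that this piece then detects \emph{every} slope on the corresponding torus. Theorems \ref{thm:thin}, \ref{thm:main} and \ref{thm:relative} are deduced in Section \ref{s:proofs}.

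Known constructions of taut foliations now produce left orders. For instance, the theorems of Li--Roberts \cite{LR} and Li \cite{Li} give the following.

\begin{introcor}
For every nontrivial knot in $S^3$, all surgeries with slope in some open interval around $0$ have left-orderable fundamental group. A closed irreducible $3$-manifold of Heegaard genus two has a taut foliation if and only if its fundamental group is left-orderable.
\end{introcor}

Several ingredients have precedents. Zung \cite{Zu} obtained orders by gluing branches of the leaf spaces of certain foliations. Sawblades appear in \cite{CD}, following Thurston, and their existence is a form of Sacksteder's theorem \cite{Sa}. Pushing holonomy along ribbons towards an attracting curve is familiar from contact approximations of foliations; see \cite{Bo}, \cite{KR} and \cite{BM}. Lemma \ref{lem:BH} adds slopes to a criterion of Antol\'in--Dicks--\v{S}uni\'c \cite{ADS}. The slopes detected on Seifert manifolds were studied in \cite{BC1}.

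\section{Background}

\subsection{Actions on $1$-manifolds}\label{ss:1mfd}

By a $1$-manifold we mean one which is oriented, connected, simply connected and second countable, but possibly not Hausdorff. Actions preserve the orientation. The facts stated before Lemma \ref{lem:sep} are standard; see \cite{Ba}, \cite{RSS} and \cite{Zh2}.

Let $L$ be a $1$-manifold. We write $x<y$ if a positively oriented interval runs from $x$ to $y$, and call $x,y$ \emph{comparable} if $x\le y$ or $y\le x$. Two intervals meet in an interval or not at all. A local homeomorphism between $1$-manifolds is injective on intervals. Each point $x$ separates $L$ into an upper and a lower side.

The \emph{lower germ} of $x$ is the germ at $x$ of an open interval $(z,x)$, and its \emph{upper germ} is that of an interval $(x,z)$. The set $D(c)$ of points having a given germ $c$ is a \emph{cataclysm}; we allow it to be a single point.

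Distinct points $x,y$ are joined by a unique \emph{broken path} $\bp{x,y}$. This is a finite sequence of closed intervals, its \emph{segments}, which may be points and which go alternately up and down. The last point of a segment and the first point of the next are distinct and form a \emph{cusp}. They share their lower germ if the former segment goes down (a \emph{valley}), and their upper germ otherwise (a \emph{peak}). Every such sequence is a broken path, and it consists of its endpoints and the points separating them. A bi-infinite sequence of this kind is a \emph{zigzag}. A homeomorphism $g$ translates a zigzag if and only if $gx$ is never comparable to $x$, and the zigzag is then unique.

\begin{definition}
Let a group $Q$ act on $L$. A \emph{$Q$-line} is a $Q$-invariant open interval which contains no point fixed by all of $Q$. A $g$-line is a $\langle g\rangle$-line.
\end{definition}

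Two $Q$-lines are equal or disjoint. If $gx>x$, then $x$ lies in the $g$-line $\bigcup_n[g^nx,g^{n+1}x]$.

A \emph{slope} of $P\cong\Z^2$ is a nonzero homomorphism $s\colon P\to\R$ up to scaling, or equivalently its kernel in $P\otimes\R$. On a $P$-line there is a nonzero translation number $\tau\colon P\to\R$. An element $p$ moves every point up if $\tau(p)>0$, and has a fixed point if $\tau(p)=0$. We call $\tau$ the slope of the line. It is determined by the action near either end.

\begin{lemma}\label{lem:sep}
Let $A$ be a $Q$-line, and let $A'$ be another $Q$-line or a point fixed by $Q$. Then $Q$ fixes a point $y$ which equals $A'$ or separates $A$ from $A'$, and one germ of $y$ is an end of $A$.
\end{lemma}

\begin{proof}
Let $y$ be the first point outside $A$ on a broken path from $A$ to $A'$. It does not depend on the endpoints of the path, so $Q$ fixes it. One of its germs lies in $A$ and is fixed by $Q$, so that germ is an end of $A$. If $A'$ is a line, it is open and disjoint from $A$, so $y\notin A'$.
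\end{proof}

\begin{lemma}\label{lem:Z2}
Let $P\cong\Z^2$ act on $L$.
\begin{enumerate}
\item If $P$ fixes a germ, then every point sufficiently far along that germ is fixed by $P$ or lies in a $P$-line.
\item If $P$ fixes no point, then either there is a unique $P$-line, or $P$ acts on a zigzag by translations, with infinite cyclic kernel on the set of segments.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a,b$ generate $P$. In (1), the points $x,a^{\pm1}x,b^{\pm1}x$ lie in one interval. If $x$ is not fixed, we may interchange and invert the generators so that $x\le ax\le bx$ and $x<bx$. The $b$-line through $x$ contains $ax$, so it is a $P$-line.

In (2), uniqueness follows from Lemma \ref{lem:sep}. If some element translates a zigzag, then $P$ preserves this zigzag and we are done. Suppose that no element does, and that there is no $P$-line. By (1), $P$ fixes no germ. An element $g$ without fixed points would have a $g$-line, unique by Lemma \ref{lem:sep} and hence a $P$-line. So $a$ fixes a point $x$ and $b$ fixes a point $y$. No fixed point $z$ of $a$ is comparable to $bz$, since the $b$-line through $z$ would be a $P$-line. Note that $a$ fixes $bx$ and all cusp points of $\bp{x,bx}$.

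Let $I$ be the first segment of $\bp{y,x}$ which is not $b$-invariant, running from $u$ to $e$. If $bu\ne u$, then $(u,bu)$ is a cusp of $\bp{x,bx}$ whose germ is fixed by $P$. So $bu=u$. If one of $I,bI$ contains the other, then $e$ and $be$ are comparable, and the one further from $u$ is an endpoint or a cusp point of $\bp{x,bx}$. This was excluded. So $I$ and $bI$ part at a cusp $(\lambda,\lambda')$ of $\bp{x,bx}$, with $\lambda\in I$ and $\lambda'\in bI$. If $b\lambda=\lambda'$, then $P$ fixes the germ of this cusp. If $b\lambda$ precedes $\lambda'$ along $bI$, then $b\lambda$ is comparable to $\lambda$. Otherwise $b^{-1}\lambda'$ precedes $\lambda$ along $I$, and is comparable to $\lambda'$. Each case is a contradiction.
\end{proof}

\subsection{Orders from cataclysms}

The next result is Zhao's construction \cite{Zh2}, applied to points instead of ends. We prove it with the rise index of Dicks and \v{S}uni\'c \cite{DS}.

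\begin{proposition}\label{prop:zhao}
Let $G$ act on $L$, and suppose that the cataclysms have a $G$-invariant family of total orders. For a cusp $(u,v)$, let $\sgn(u,v)$ be $1$ if $u$ precedes $v$ and $-1$ otherwise. For $x\neq y$, let $n(x,y)$ be the number of upward segments of $\bp{x,y}$, minus the number of downward segments, plus the sum of the signs of the cusps. Then the relation $n(x,y)>0$ is a $G$-invariant total order on $L$.
\end{proposition}

\begin{proof}
The function $n$ is invariant, antisymmetric and takes odd values. So it suffices to show that $n(x,y)+n(y,z)+n(z,x)=\pm1$ for distinct $x,y,z$.

Mark these three points and the cusp points of the three broken paths. Replace each marked point by an upward path of two edges, replace each remaining open interval by an edge, and glue along common germs. This gives a finite oriented tree in which the broken paths are geodesics. At each vertex, order the outgoing edges before the incoming ones, and order each kind by the cataclysm. Then $n$ is the sum of a term $\pm1$ for each edge crossed, according to its direction, and a term $\pm1$ for each interior vertex, according to the order of the two edges used there. In the cyclic sum, all terms cancel except those at the center of the tripod. There we find either one term, or the three comparisons around a totally ordered triple. In both cases the sum is $\pm1$.
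\end{proof}

\subsection{Order-detection of slopes}\label{ss:detection}

Let $N$ be irreducible, with boundary a union of incompressible tori. A \emph{peripheral} subgroup of $\pi_1(N)$ is a conjugate of the group of a boundary torus. A \emph{multislope} $s$ is a choice of slope on each boundary torus, and it gives a slope $s_P$ of each peripheral subgroup $P$.

\begin{definition}[\cite{BC2}]
A left order on $\pi_1(N)$ \emph{detects} $s$ if, for each peripheral subgroup $P$, the elements $p\in P$ with $s_P(p)>0$ all have the same sign. We then call $s$ \emph{order-detected}.
\end{definition}

Since the space of left orders is compact, the order-detected multislopes form a closed set. We will use \cite[Theorem 1.3]{BC2}, in the version for multislopes proved in the same paper; see also \cite[Section 4]{ClL}. It rests on work of Bludov and Glass.

\begin{theorem}[\cite{BC2}]\label{thm:glue}
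Let $N_1,N_2$ be as above, each with an order-detected multislope. Glue a boundary torus of $N_1$ to one of $N_2$ so that the two slopes agree. Then the fundamental group of the result has a left order which detects the remaining slopes.
\end{theorem}

\subsection{Generic parameters}

We use the following form of Fort's theorem \cite{Fo} twice.

\begin{lemma}\label{lem:fort}
Let $\mathcal P$ be a Baire space, let $Y$ be an open subset of $\R^n$, and let $Z\subset\mathcal P\times Y$ be a countable union of closed sets. For $p$ in a residual set, every $(p,y)\in Z$ \emph{persists}: for each neighborhood $U$ of $y$ and all $p'$ close enough to $p$, there is $y'\in U$ with $(p',y')\in Z$.
\end{lemma}

\begin{proof}
Write $Z=\bigcup Z_i$ with $Z_i$ closed. For each compact rational box $C\subset Y$, the projection of $Z_i\cap(\mathcal P\times C)$ to $\mathcal P$ is closed. Take $p$ outside the boundaries of these projections.
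\end{proof}

\begin{lemma}\label{lem:disjoint}
Let $E,E'$ be compact nowhere dense subsets of an open interval. There are compactly supported homeomorphisms $\sigma$, arbitrarily close to the identity, with $\sigma(E)\cap E'=\emptyset$.
\end{lemma}

\begin{proof}
Cover $E$ by finitely many short disjoint open intervals. Inside each one, compress $E$ into a subinterval which misses $E'$.
\end{proof}

\section{Proof of Theorem \ref{thm:generic}}\label{s:generic}

Let $\F$ be a taut foliation of a rational homology sphere $M$, and let $G=\pi_1(M)$. Novikov's theorem holds for $C^0$ foliations \cite{So}. So, for any taut foliation of $M$, the leaves are $\pi_1$-injective, the lift to $\widetilde M$ has a $1$-manifold $L$ as leaf space, and the point stabilizers in $L$ are the groups of the leaves.

\subsection{A Baire space of foliations}

Fix a one-dimensional foliation transverse to $\F$ \cite[Chapter IV]{HH}, and call its arcs \emph{vertical}. Choose finitely many charts $D^2\times[-3,3]$, in which $\F$ is horizontal and these arcs are vertical, so that the sets $\operatorname{int}D^2\times(-1,1)$ cover $M$.

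Consider the foliations such that, in each chart, the plaque through $(0,t)$ is the graph of a function $u(\cdot,t)$ on $D^2$ for $|t|\le2$, where $u$ is continuous, strictly increasing in $t$, and satisfies $|u-t|<1/2$. We give them the topology of uniform convergence of the functions $u$. Tuples of such functions form a $G_\delta$ subset of a Banach space. Within this set, the condition that plaques match locally on overlaps is closed. So these foliations form a Baire space.

A compact leaf separates $M$. Hence it meets no closed transversal, and meets each vertical arc at most once. A noncompact leaf meets some vertical arc twice, and so meets a closed transversal. Thus a foliation is taut exactly when it has no compact leaf, and exactly when every leaf meets some vertical arc twice. By compactness, the last condition is open. Let $\Fol$ be the open set of taut foliations in our space.

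Fix a countable set $\Sigma$, contained in the central arcs $\{0\}\times(-2,2)$ and dense in each. A holonomy map between central arcs is a composition of chart transitions, so it is defined and continuous on an open set of pairs (foliation, point). Countably many such families include all holonomy germs. Consider the finite systems of equations in one point $t$, each of the form $\eta(t)=\eta'(t)$ for holonomy maps $\eta,\eta'$, or $t=x_0$ with $x_0\in\Sigma$. By Lemma \ref{lem:fort}, there is a dense set of $\F_0\in\Fol$ at which every solution of every such system persists. We fix such an $\F_0$, with leaf space $L$, and show that its action is thin.

\subsection{Sawblades}

\begin{definition}
A \emph{sawblade} is an embedded annulus $C\times[0,1]$ with vertical fibers, such that the \emph{core} $C\times\{0\}$ lies in a leaf and all other curves cut out by leaves spiral onto the core. We call the spiralling halves of these curves \emph{spiral rays}.
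\end{definition}

A spiral ray is proper in its leaf, and accumulates in $M$ only on the core.

\begin{lemma}
Every minimal set of $\F_0$ meets the interior of a sawblade whose core does not bound a compact subsurface of its leaf.
\end{lemma}

\begin{proof}
Let $E\subset L$ correspond to the minimal set. It is closed, has no isolated points, and each of its orbits is dense in it. Fix a compact interval $J_0$ whose interior meets $E$, and open intervals $I_n$ shrinking to a point of $E$. For a compact interval $J$, let $N_n(J)$ be the least number of translates of $I_n$ which cover $J\cap E$. This function is $G$-invariant. It is additive, up to an error of $2$, when an interval is cut in two.

Suppose that $N_n(J_0)\to\infty$. An ultralimit of $N_n/N_n(J_0)$ is then an invariant additive function on compact intervals. It is finite, and positive on each interval whose interior meets $E$, because finitely many translates of such an interval cover any compact part of $E$. As $L$ is simply connected, summing this function with signs along a path from $x$ to $gx$ defines a homomorphism $G\to\R$. It is nonzero since orbits are dense in $E$. This contradicts $b_1(M)=0$.

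So $N_n(J_0)$ is bounded. By the pigeonhole principle there is a compact interval $J$, with endpoints in $E$ and interior meeting $E$, which lies in a translate of every $I_n$. For large $n$ a translate of $I_n$ lies in the interior of $J$. Hence $gJ\subset\operatorname{int}J$ for some $g$. The iterates of an endpoint of $J$ converge to a fixed point of $g$ in $E$, at which the germ of $g$ on $E$ is nontrivial.

The group of a leaf is generated by simple loops. So a leaf of the minimal set contains a simple closed curve $\gamma$ whose holonomy $f$ moves points of the minimal set arbitrarily close to $\gamma$. Iterating $f$ or $f^{-1}$ on such a point leads to a fixed point. This gives a sawblade through the point, whose core $C$ is $\gamma$ or a nearby vertical lift of $\gamma$.

Suppose that $C$ bounds a compact subsurface $Y$ of its leaf. Then the holonomy of some non-separating simple closed curve $\gamma'\subset\operatorname{int}Y$ moves points of the minimal set arbitrarily close to $Y$, on the side of the sawblade. Repeat the construction on that side, to obtain a core $C'$. If $C'=\gamma'$ we are done. Otherwise, take an arc in $Y$ with endpoints on $C$ which crosses $\gamma'$ once. Lift it to the leaf of $C'$ and prolong it by two spiral rays of the first sawblade. This proper path crosses $C'$ once, so $C'$ does not bound.
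\end{proof}

Choose one such sawblade for each minimal set. From now on, cores and spiral rays refer to these. A core lies in its minimal set, so each leaf contains at most one core.

Let $Y$ be a compact subsurface of a leaf $\lambda$. An unbounded component of $\lambda\setminus Y$ accumulates on a minimal set, so it meets a sawblade arbitrarily near the core. Since $Y$ meets only finitely many plaques, this component contains a spiral ray.

\subsection{Shearing along a leaf}

Let $\lambda$ be a leaf. We measure heights on vertical arcs so that $\lambda$ has height $0$, and so that the sawblade is on the positive side if $\lambda$ contains a core. Let $Y\subset\lambda$ be a compact connected subsurface with only unbounded complementary components, whose interior contains the core if there is one. Let $a\subset Y$ be a properly embedded arc which misses the core.

\begin{lemma}\label{lem:shear}
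Let $\alpha\subset\operatorname{int}Y$ be a path which crosses $a$ once, and write its holonomy as $\eta_2\eta_1$, split at the crossing. Let $\beta\subset\operatorname{int}Y\setminus a$ be a loop, equal to the core if $\lambda$ has one. There is an open interval $J\ni0$ with the following property. To each homeomorphism $\sigma$ compactly supported in $J$ and close to the identity corresponds $\F_\sigma\in\Fol$, with $\F_\sigma\to\F_0$ as $\sigma\to\mathrm{id}$, such that on a fixed neighborhood of $0$:
\begin{enumerate}
\item the holonomy of $\beta$ is unchanged;
\item the holonomy of $\alpha$ is $\eta_2'\sigma\eta_1'$, where $\eta_i'=\eta_i$ at heights $\le0$, and at all heights if $\lambda$ has no core.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a spiral ray in the complementary component at each end of $a$. Push the two rays sideways in $\lambda$, by different amounts, so that they accumulate on disjoint parallel copies of the cores. Join them to the ends of $a$ by paths outside $Y$. Smooth the finitely many crossings, keeping the curve connected. We get a properly embedded line $\ell\subset\lambda$ with $\ell\cap Y=a$. If $\lambda$ has no core, the curves on which $\ell$ accumulates lie in other leaves. If it has one, then $\lambda$ lies in a minimal set, and both curves are copies of that core in $Y\setminus a$, approached from the positive side.

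Lift a narrow band around $\ell$ vertically to the leaves through a small interval $J$. This is possible along all of $\ell$, because the holonomy contracts along both ends. For small $J$, successive turns of each end have disjoint ranges of heights. So the lifts fill an embedded box $\R\times[0,1]\times J$, foliated horizontally. Replace its leaves by the graphs of the linear isotopy from the identity to $\sigma$, parametrized by $[0,1]$.

Locally, the result $\F_\sigma$ is the image of $\F_0$ under a vertical homeomorphism which tends to the identity with $\sigma$. This also holds along the limit curves, where the box has infinitely many disjoint sheets whose heights tend to $0$. So $\F_\sigma$ is a foliation and $\F_\sigma\to\F_0$. A thin box misses a neighborhood of $\beta$. It meets a neighborhood of $\alpha$ only at the crossing and, if $\lambda$ has a core, at positive heights near the limit curves. This gives (1) and (2).
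\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
First we prove (T2). It suffices to show that the leaf $\lambda$ through any $x_0\in\Sigma$ is a plane, since these leaves are dense in $L$. Suppose it is not.

If $\lambda$ has no core, take $Y$ containing $x_0$ and not a disk, take $a$ non-separating, and let $\alpha$ be a loop at $x_0$. The holonomy of $\alpha$ fixes $x_0$ for $\F_0$, but not for $\F_\sigma$ when $\sigma(0)\ne0$. This contradicts persistence.

If $\lambda$ has a core $C$, we may assume $x_0\notin C$. As $C$ does not bound, $x_0$ can be joined to $\partial Y$ in $Y\setminus C$. So we can choose $a$ separating $x_0$ from $C$, and $\alpha$ going from $x_0$ to $C$. For $\F_0$, the holonomy of $\alpha$ takes $x_0$ to a fixed point of the holonomy of $C$. When $\sigma(0)>0$ it takes $x_0$ to a small positive height, where there is no such fixed point. This is again a contradiction.

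Next we prove (T1). Suppose that $\pi_1(\lambda)$ is not cyclic. Let $\beta$ be the core of $\lambda$ if there is one, and otherwise any simple closed curve which does not bound. Take $Y\supset\beta$ with $\chi(Y)<0$, and cut it along $\beta$. Some piece has negative Euler characteristic, and every piece contains a component of $\partial Y$. So there is a non-separating arc $a\subset Y$ which misses $\beta$. Let $\alpha$ be a loop based on $\beta$ which crosses $a$ once.

Let $E$ be the fixed set of the holonomy of $\beta$ in a small compact neighborhood of $0$. It is nowhere dense by (T2), and it contains no positive height if $\beta$ is a core. By Lemma \ref{lem:shear}, if the holonomies of $\alpha$ and $\beta$ for $\F_\sigma$ have a common fixed point near $0$, then $\sigma(\eta_1E)$ meets $\eta_2^{-1}E$. Lemma \ref{lem:disjoint} gives arbitrarily small $\sigma$ for which this fails. So the common fixed point $0$ does not persist, a contradiction.

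Finally we prove (T3). Suppose that distinct fixed points $x_n$ of $h$ lie in one orbit and converge to $y$ in $I$. Then $h$ fixes $y$. By (T1), the $x_n$ project to an annulus leaf $\lambda$ and $y$ projects to an annulus leaf $\mu$. Let $\gamma\subset\mu$ be an essential simple closed curve, equal to the core if $\mu$ has one. Some power of $\gamma$ represents $h$. Its vertical lifts to the heights $x_n$ are essential loops $\gamma_n\subset\lambda$. They converge to $\gamma$ in $M$ and leave every compact subset of $\lambda$, so we may assume that they tend to one end of $\lambda$.

A spiral ray going out this end meets $\gamma_n$ for all large $n$. Its core therefore meets $\gamma$, and so equals $\gamma$. But then $\gamma_n$ is a closed leafwise curve in the sawblade other than the core, which is impossible.
\end{proof}

\section{Folding a $1$-manifold}\label{s:fold}

In this section and the next, $\Gamma$ is the fundamental group of an orientable hyperbolic $3$-manifold of finite volume, compact or not. Each nontrivial element lies in a unique maximal abelian subgroup. These subgroups are malnormal, and are infinite cyclic or peripheral.

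\begin{definition}
An action of a subgroup of $\Gamma$ is \emph{tame} if it satisfies (T2) and each point stabilizer is cyclic or peripheral.
\end{definition}

For a tame action, the points with nontrivial stabilizer form a countable union of compact nowhere dense subsets of intervals. In particular, points with trivial stabilizer are dense.

\begin{definition}
Let $\Gamma$ act tamely on $L$. A \emph{fold} consists of:
\begin{enumerate}
\item a set $\Lambda$ of at least two points, with a common lower germ and a common stabilizer $K\cong\Z$, whose translates are pairwise equal or disjoint;
\item a tame action on $B=[0,1)$ of the stabilizer $S$ of $\Lambda$, which is abelian because it normalizes $K$;
\item increasing embeddings $j_\lambda\colon B\to L$ for $\lambda\in\Lambda$, with $j_\lambda(0)=\lambda$ and $j_{g\lambda}(gb)=gj_\lambda(b)$ for $g\in S$.
\end{enumerate}
The \emph{folded space} $L'$ is the quotient of $L$ by the equivalence relation generated by the \emph{jumps} $\gamma j_\lambda(b)\sim\gamma j_\mu(b)$, for $\gamma\in\Gamma$, $b\in B$ and $\lambda\ne\mu$. Folds at upper germs are defined by reversing the orientation.
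\end{definition}

Let $\T$ be the graph with vertex set $L\sqcup(\Gamma\times_SB)$ in which $[\gamma,b]$ is joined to $\gamma j_\lambda(b)$ for each $\lambda\in\Lambda$. Its components correspond to the points of $L'$.

\begin{lemma}\label{lem:fold}
The graph $\T$ is a forest, $L'$ is a $1$-manifold, and $L\to L'$ is a local homeomorphism.
\end{lemma}

\begin{proof}
Consider a chain $x_0,\dots,x_n$ of $n\ge1$ jumps, where the $i$th jump uses the translate $\Lambda_i$ of $\Lambda$ and $\Lambda_i\ne\Lambda_{i+1}$. We claim that $x_0$ and $x_n$ are not comparable. Take a counterexample with $n$ least.

The points of one $\Lambda_i$ have the same points strictly below them. So we can choose $\Lambda_*$ among the $\Lambda_i$ such that no point of any $\Lambda_i$, and hence no $x_i$, is strictly below $\Lambda_*$. For $\lambda\in\Lambda_*$, let $V(\lambda)$ be the union of $\lambda$ and its upper side. These sets are disjoint. A point outside $V(\lambda)$ is comparable to a point inside only if it is strictly below $\lambda$. Therefore $x_0\in V(\lambda)$ if and only if $x_n\in V(\lambda)$.

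If $\Lambda_i\ne\Lambda_*$, then $\Lambda_i$ misses $\lambda$ and so lies on one side of it. As $x_{i-1}$ and $x_i$ are comparable to points of $\Lambda_i$, the $i$th jump neither enters nor leaves $V(\lambda)$. A jump using $\Lambda_*$ passes from one set $V(\lambda)$ to another. So $\Lambda_*$ is used at least twice. If jumps $i<j$ are consecutive uses, then $x_i$ and $x_{j-1}$ lie in the same $V(\lambda)$. Hence they lie on the same folded interval, and are comparable. This is a shorter counterexample, and the claim follows.

By the claim, $\T$ is a forest and $L\to L'$ is injective on intervals. Each jump extends to an increasing local homeomorphism which respects the relation; at $b=0$ we extend it by the identity on the common lower germ. So the quotient map is open, and is therefore a local homeomorphism onto an oriented manifold.

Finally, a covering of $L'$ has a section over $L$. By uniqueness of path lifting, starting from the common lower germ, this section takes the same value at both ends of each jump. So it descends to $L'$, and $L'$ is simply connected.
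\end{proof}

Call an edge of $\T$ \emph{rigid} if its point $b\in B$ is fixed by $K$. The other edges have trivial stabilizer. A \emph{cluster} is a component of the graph formed by all vertices and the rigid edges. We record two consequences.
\begin{enumerate}
\item[(C1)] Two points of $L$ fixed by the same nontrivial element are identified only if they lie in one cluster. Indeed, the element fixes the path between them in $\T$.
\item[(C2)] Let $Z$ be the maximal abelian subgroup containing $K$. If one edge of a cluster has stabilizer $K$, then all its edges come from translates of the fold by $Z$, and the stabilizer of the cluster lies in $Z$. This follows from malnormality, because vertex stabilizers are abelian.
\end{enumerate}

A fold can be deformed without changing its clusters. Choose one point $\lambda$ in each $S$-orbit in $\Lambda$. On each $K$-line $W\subset B$, precompose $j_\lambda$ with a $K$-equivariant homeomorphism $\varphi_{\lambda,W}$ of $W$, and extend by $S$-equivariance. The parameter $\varphi=(\varphi_{\lambda,W})$ ranges over a countable product of Polish groups.

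\begin{lemma}\label{lem:position}
Fix a nonempty open set in each factor. There is a parameter in the product of these sets for which $L'$ satisfies (T2), and the stabilizer of each point of $L'$ is cyclic or is the stabilizer of a cluster over that point.
\end{lemma}

\begin{proof}
Mark the vertices with nontrivial stabilizer. Mark also an invariant countable dense set of points of $L$ with trivial stabilizer. The marked set is a countable union of compact nowhere dense subsets of intervals. Let $\G$ be the quotient by $\Gamma$ of the graph formed by all vertices and the non-rigid edges. For each chosen $\lambda$ it has one edge for each $K$-orbit in the $K$-lines of $B$.

\begin{claim}
For a residual set of parameters, no finite subgraph of $\G$ has an edge $e$ such that, once $e$ is removed, each end of $e$ lies in a component containing a marked vertex or a cycle.
\end{claim}

Such a subgraph is described by points $w_1,\dots,w_n$ representing distinct edges, subject to finitely many conditions. An incidence says that a given element of $\Gamma$ takes an end of $w_i$ to an end of $w_j$. A mark says that an end lies in one of our compact nowhere dense sets. There are countably many such systems. Each has an $F_\sigma$ set of solutions, as one sees by confining the ends to compact intervals. The product of the open sets is a Baire space. So by Lemma \ref{lem:fort} it suffices to show that no solution persists.

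Fix a solution, and small neighborhoods of the $w_i$ on which $\varphi$ can be changed independently. Each edge gives a local homeomorphism between neighborhoods of its ends. So, in a connected subgraph, the position of one vertex determines the others by local homeomorphisms. If the subgraph has a marked vertex, each position is confined to a compact nowhere dense set. If it has a cycle, the position of a vertex on the cycle is a fixed point of the composition around it. An arbitrarily small change of $\varphi$ on one edge of the cycle makes this fixed set nowhere dense. Thus both ends of $e$ are confined to compact nowhere dense sets, which do not depend on $\varphi$ near $e$. By Lemma \ref{lem:disjoint}, an arbitrarily small change of $\varphi$ near $e$ removes all nearby solutions. This proves the claim.

For such a parameter, each component of $\G$ is a tree with one marked vertex, or has no marked vertex and at most one cycle. Let $\T_0$ be a component of $\T$. If it has no marked vertex, then it has no rigid edge, and its stabilizer acts freely on it with quotient a component of $\G$. So the stabilizer is cyclic.

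Suppose that $\T_0$ has a marked vertex. No nontrivial reduced path of non-rigid edges, with unmarked interior vertices, joins two marked vertices. Indeed, it would project to a reduced path in a tree with only one marked vertex. Since the ends of rigid edges are marked, the marked vertices of $\T_0$ form a single cluster. This cluster has the same stabilizer as $\T_0$. In particular, the additional marked points still have trivial stabilizer in $L'$, which gives (T2).
\end{proof}

We will need to keep track of slopes under folding.

\begin{definition}
Let $P$ be peripheral. We say that $L$ \emph{has slope $s$ at $P$} if there is a $P$-line and every $P$-line has slope $s$.
\end{definition}

\begin{lemma}\label{lem:slope}
Let $L\to L'$ be an equivariant local homeomorphism, where $L$ has slope $s$ at $P$. Suppose that each germ of each $P$-fixed point of $L'$ either is the image of a $P$-fixed germ of $L$, or lies in a $P$-invariant interval all of whose $P$-lines have slope $s$. Then $L'$ has slope $s$ at $P$.
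\end{lemma}

\begin{proof}
The image of a $P$-line is a $P$-line of slope $s$. By Lemma \ref{lem:sep}, any other $P$-line has an end which is a germ of a fixed point. If this germ comes from a $P$-fixed germ of $L$, then the latter is an end of a $P$-line by Lemma \ref{lem:Z2}(1). In both cases the slope, read at this end, is $s$.
\end{proof}

\section{Hyperbolic pieces}\label{s:hyp}

The goal of this section is the following result. When there are no peripheral subgroups, it says that $\Gamma$ is left-orderable.

\begin{proposition}\label{prop:hyp}
Let $\Gamma$ have a thin action on $L$. Let $s$ be a multislope such that $s_P$ is the slope of the $P$-line whenever a peripheral subgroup $P$ has one. Then $s$ is order-detected.
\end{proposition}

By Lemma \ref{lem:Z2}, the other peripheral subgroups translate zigzags, and their slopes are unrestricted. Order-detection is a closed condition. So we may assume, for each such $P$, that $s_P$ is rational and does not vanish on the kernel of the action on the segments.

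\subsection{Turning zigzags into lines}

\begin{lemma}\label{lem:zigzag}
There is a tame action of $\Gamma$ which has slope $s_P$ at every peripheral subgroup $P$.
\end{lemma}

\begin{proof}
We modify $L$ in finitely many steps. At each stage the action is tame, and each peripheral $P$ either has slope $s_P$ or translates a zigzag with its original kernel.

Suppose that $P$ translates a zigzag with kernel $K$. Elements of $P\setminus K$ have no fixed points, so every point fixed by $K$ has stabilizer $K$. This includes the cusp points. Take a valley $(u,v)$, with a segment $I$ going down from $p$ to $u$, and a segment $I'$ going up from $v$ to $p'$. Let $U$ be a $K$-invariant open interval representing the upper germ of $p$, for instance the union of the $K$-translates of a short one. By malnormality, the translates of $\Lambda=\{u,v\}$ are equal or disjoint, and $\Lambda$ has stabilizer $K$.

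We will use Denjoy blow-ups. To insert a compact $K$-interval $J$ at a $K$-fixed point $w$ is to replace $\Gamma w$ by $\Gamma\times_KJ$. If $J$ satisfies (T2), this preserves tameness, slopes and zigzags. The only points of $\Gamma w$ fixed by $K$ are those of $Pw$. So the blow-up does not change the conjugacy class of the $K$-action on an invariant interval which misses $Pw$.

\smallskip
\noindent\textbf{Case 1:} there are at least two $P$-orbits of valleys. Insert at $v$ a copy of $I\cup U$, with a top endpoint added. Fold $I\cup U$ with this copy, taking $S=K$ and a parameter given by Lemma \ref{lem:position}. The $P$-translates of the two folded intervals are pairwise disjoint. So by (C2), each cluster with an edge has two edges and cyclic stabilizer, and the new action is tame.

The germ above the peak at $p$ now lies in $I'$. Hence the upward segment which ended at this peak continues to $p'$. By (C1), the other cusps survive. So $P$ translates a zigzag with one orbit of valleys fewer.

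\smallskip
\noindent\textbf{Case 2:} there is one $P$-orbit of valleys. Then $P=K\times\langle g\rangle$, where the peak after $I'$ is $(p',gp)$. Insert a copy of $I'$ at $u$ and a copy of $I$ at $p'$. After this, the actions of $K$ on $I$ and $I'$ are conjugate. Fold $I\cup U$ with $I'\cup gU$, by a $K$-equivariant homeomorphism $\psi$ which takes $I$ to $I'$ and agrees with $g$ on the fixed points of $K$ in $U$.

In the folded space, $P$ preserves the image of $U$, and $g$ acts on it as $\psi^{-1}g$. For each $K$-line $W\subset U$ we are free to choose $\psi|_W$. Choose it so that $P$ has slope $s_P$ on $W$, and so that $\psi^{-1}g$ has an attracting periodic orbit on the circle $W/K$. The slope is then the same for all nearby choices. So Lemma \ref{lem:position} provides a parameter for which all these slopes equal $s_P$.

By (C2), up to translation, a cluster with an edge either joins a point of $I$ to a point of $I'$ and has stabilizer $K$, or joins the $P$-translates of a point of $U$ and has stabilizer $P$. So the new action is tame, and all fixed points of $P$ lie in the image of $U$. There is a $K$-line in $U$ by (T2). By Lemma \ref{lem:sep}, every $P$-line meets the image of $U$, and so is the image of some $W$. Hence the new space has slope $s_P$ at $P$.

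\smallskip
In both cases, let $P'$ be peripheral and not conjugate to $P$. A zigzag of $P'$ survives by (C1). A point of the folded space fixed by $P'$ comes from a cluster with no edges, that is, from a point of $L$ fixed by $P'$. So a slope at $P'$ survives by Lemma \ref{lem:slope}. After finitely many steps no zigzag remains.
\end{proof}

\subsection{Making the cataclysms orderable}

\begin{lemma}\label{lem:max}
There is a tame action with slope $s_P$ at every peripheral $P$ which also has the following property. Let $c$ be a germ with stabilizer $H$, let $\lambda\in D(c)$ have stabilizer $K\neq1$, and let $Z$ be the maximal abelian subgroup containing $K$. Then
\begin{equation}\tag{$*$}
Z\cap H=K,\qquad\text{or}\qquad Z\text{ is peripheral, } Z\le H\text{ and }K=\ker s_Z.
\end{equation}
\end{lemma}

\begin{proof}
Start with the action on $L$ from Lemma \ref{lem:zigzag}. Consider the invariant equivalence relations on $L$ whose quotient map is a local homeomorphism onto a $1$-manifold, on which the action is tame and has the slopes $s_P$.

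The union of a chain of such relations is again one. Its quotient map is open and injective on intervals. A covering of the quotient is trivial at each stage, and hence trivial. A point stabilizer is an increasing union of subgroups of a finitely generated abelian group, so it is attained at some stage. The action of this stabilizer near the point is the same at that stage and in the limit. This gives tameness, and gives the slopes by Lemma \ref{lem:slope}. By Zorn's lemma there is a maximal relation. We replace $L$ by its quotient, and check $(*)$. We may assume that $K$ is cyclic and that $c$ is a lower germ.

First, if $Q=Z\cap H$ has rank two, then $Z\le H$. Indeed, by tameness $Q$ and $Z$ have the same fixed points. If these accumulate at $c$, then $Z$ fixes $c$. Otherwise $c$ is an end of a $Q$-line $A$, by Lemma \ref{lem:Z2}(1). No fixed point of $z\in Z$ can separate $A$ from $zA$. So $zA=A$ by Lemma \ref{lem:sep}, and $Z$ fixes $c$.

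Let $S=\ker s_Z$ if $Z$ is peripheral, $Z\le H$ and $s_Z(K)=0$. Otherwise let $S=Z\cap H$. We must show that $S=K$, so suppose not. Then $\Lambda=S\lambda$ has at least two points, its translates are equal or disjoint, and its stabilizer is $S$. Let $B$ be a $K$-invariant half-open interval going up from $\lambda$. We extend the action of $K$ on $B$ to $S$, fixing the fixed points of $K$, by treating each $K$-line separately.

If $S$ is cyclic, let it act by translations. Otherwise $S=Z$ is peripheral and $s_Z(K)\ne0$. If $s_Z$ is irrational, let $Z$ act by translations with slope $s_Z$. If it is rational, write $Z=\langle m,l\rangle$ with $s_Z(l)=0$. Let $m$ act on $\R$ by $t\mapsto t\pm1$, and $l$ by a commuting homeomorphism with fixed set $\Z$. In each model $K$ acts freely, so with the right sign its action is conjugate to the given one.

This defines a fold. Choose its parameter by Lemma \ref{lem:position}, and consider a cluster whose edges have stabilizer $K$. By (C2), its vertices in $\Gamma\times_SB$ have stabilizer $S$, which permutes their neighbors transitively. So its vertices in $L$ form one $S$-orbit, with a common stabilizer $K'\ge K$, and the cluster has stabilizer $SK'\le Z$. This group is cyclic unless $S$ or $K'$ is peripheral. So the folded action is tame.

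A point of the folded space with peripheral stabilizer thus comes from such a point of $L$, or from a fixed point in a translate of $B$ when $S=Z$. The lower germ at $0\in B$ is $c$. Hence Lemma \ref{lem:slope} shows that the slopes are preserved. This contradicts maximality.
\end{proof}

\begin{lemma}\label{lem:BH}
Let $H\le\Gamma$ have infinite index. Let $K\le H$ be trivial, or else cyclic or peripheral and satisfying $(*)$. Then $H/K$ has an $H$-invariant total order such that, for each peripheral $P\le H$ other than $K$, the elements with $s_P(p)>0$ all move the coset $K$, and move it in the same direction.
\end{lemma}

\begin{proof}
Let $H'$ be finitely generated, with $K\lneq H'\le H$. We first find a nonzero homomorphism $\phi\colon H'\to\R$ which vanishes on $K$, and restricts to a multiple of $s_P$, possibly zero, on each peripheral $P\le H'$.

Suppose that $H'$ is abelian. If $K=1$ this is clear. If $K\ne1$, then $(*)$ shows that $K=\ker s_Z$, and we restrict $s_Z$. Suppose that $H'$ is not abelian, and let $t$ be the number of $H'$-conjugacy classes of peripheral subgroups contained in it. A compact core of the corresponding cover has a boundary torus for each class. It also has a boundary component of genus at least two, since otherwise the cover would have finite volume. By duality, $b_1(H')\ge t+2$. We are imposing at most $t+1$ linear conditions, so $\phi$ exists.

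The order we want corresponds to a function $\epsilon\colon H\to\{-1,0,1\}$ with the following properties. Its zero set is $K$; we have $\epsilon(g^{-1})=-\epsilon(g)$; we have $\epsilon(gg')=\max(\epsilon(g),\epsilon(g'))$ when both values are nonnegative; and $\epsilon$ is constant on $\{s_P>0\}$ for each $P$ in the statement. Note that these sets miss $K$ by $(*)$. By compactness, it suffices to meet the conditions on a finite set $X\subset H$, for a finite family $\mathcal Q$ of peripheral subgroups.

Let $H_0$ be generated by $K$, $X$ and the groups in $\mathcal Q$. As long as $H_i\ne K$, choose $\phi_i$ on $H_i$ as above. Let $H_{i+1}$ be generated by $K$ and those members of $X$ and $\mathcal Q$ which lie in $\ker\phi_i$. At least one member is lost at each step, so the process ends at $K$. For $g\in X\setminus K$, let $\epsilon(g)$ be the sign of the first nonzero $\phi_i(g)$. This has the required properties.
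\end{proof}

\subsection{Proof of Proposition \ref{prop:hyp}}

Take the action given by Lemma \ref{lem:max}.

Suppose first that some germ $c$ has a finite orbit. If $\gamma c\ne c$, then the broken path between these two germs has a cusp, or contains a point of $D(c)\cup D(\gamma c)$. A subgroup of finite index would fix such a point, contrary to tameness. So $\Gamma$ fixes $c$. Choose points $x_n$ with trivial stabilizer tending to $c$, and a nonprincipal ultrafilter. Declare $g\prec g'$ if $gx_n<g'x_n$ for almost all $n$. This is a left order. For each peripheral $P$, Lemma \ref{lem:Z2}(1) puts $x_n$ in a $P$-line for large $n$. So the order detects $s$.

Now suppose that all germ stabilizers have infinite index. Choose one germ $c$ in each $\Gamma$-orbit, with stabilizer $H$. Order each $H$-orbit in $D(c)$ by Lemma \ref{lem:BH}, put these orbits in any order, and extend equivariantly. Proposition \ref{prop:zhao} gives an invariant total order on $L$. The orbit of a point $x$ with trivial stabilizer then gives a left order on $\Gamma$. It remains to show, for each peripheral $P$, that the sign of $n(x,px)$ is constant on $\{s_P>0\}$.

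This is clear if $x$ lies in a $P$-line. Otherwise, let $\Omega$ be the union of the $P$-lines and the fixed points of $P$. It is open by Lemma \ref{lem:Z2}(1). So a broken path from a $P$-line to $x$ has a first point $\lambda\notin\Omega$. Let $c$ be the germ through which the path enters $\lambda$, say a lower germ. Either $c$ is a germ of a point of $\Omega$, or it lies in $\Omega$. If fixed points accumulate at $c$, or if $c$ is an end of a $P$-line, then $P$ fixes $c$. This leaves two cases.

\smallskip
\noindent\textbf{Case 1:} $P$ fixes $c$. For $s_P(p)>0$ we have $p\lambda\ne\lambda$, by $(*)$. The path $\bp{x,px}$ goes from $x$ to $\lambda$, crosses the cusp $(\lambda,p\lambda)$, and then follows the image of its first part backwards. The two parts cancel, so $n(x,px)=\sgn(\lambda,p\lambda)$. This is constant by Lemma \ref{lem:BH}.

\smallskip
\noindent\textbf{Case 2:} $c$ is the lower germ of a point $a$ of a $P$-line. Scale $s_P$ so that $pa>a$ when $s_P(p)>0$. The path $\bp{x,px}$ goes from $x$ to $\lambda$ and crosses the cusp $(\lambda,a)$. It then rises to $p\lambda$ and continues, with no cusp there, along the image of its first part backwards. So $n(x,px)=\sgn(\lambda,a)$, which does not depend on $p$. \qed

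\section{Seifert pieces}\label{s:seifert}

Let $N$ be a Seifert manifold with nonempty incompressible boundary which embeds in a rational homology sphere. Every torus in $N$ separates, so the base orbifold is planar or is a projective plane with holes. Let $G=\pi_1(N)$ have a thin action on $L$, and let $h$ be the class of a regular fiber. The subgroup $\langle h\rangle$ is normal.

\begin{lemma}\label{lem:fiber}
The fibration can be chosen so that, whenever a peripheral subgroup translates a zigzag, the kernel is $\langle h\rangle$.
\end{lemma}

\begin{proof}
Suppose that $h$ is not in such a kernel $K$. Then $h$ translates the zigzag, so $G$ preserves it. The kernel of the action of $G$ on its segments is a normal subgroup containing $K$, and is cyclic by (T1). So $G$ is virtually $\Z^2$, and $N$ is $T^2\times I$ or the twisted $I$-bundle over the Klein bottle. In these manifolds, any boundary slope contained in a normal cyclic subgroup is the fiber of some fibration.
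\end{proof}

\begin{proposition}\label{prop:seifert}
There is an order-detected multislope $s$ on $N$ such that $s_P$ is the slope of the $P$-line whenever a peripheral subgroup $P$ has one.
\end{proposition}

\begin{proof}
Fix a fibration as in Lemma \ref{lem:fiber}. Call a boundary torus \emph{horizontal} if its group has a line on which $h$ acts freely, and \emph{vertical} otherwise.

Suppose that $h$ fixes a point $x$. Then it fixes all of $Gx$. A broken path between fixed points of $h$ has $h$-invariant segments, so by (T3) it contains finitely many points of $Gx$. Thus the points of $Gx$, viewed as nested partitions of $L$, are the edges of an oriented simplicial tree $T_x$ on which $G$ acts \cite[Chapter II]{DD}. Edge stabilizers are cyclic, and $h$ acts trivially. By Lemma \ref{lem:sep}, only finitely many points of $Gx$ separate an $h$-line from $x$. So each $h$-line determines a vertex. The group of a horizontal torus fixes the vertex of its line, and it fixes no other vertex because it is not cyclic.

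\smallskip
\noindent\textbf{Case 1:} there is no vertical torus. Let $A$ be the line of a peripheral subgroup. We claim that $G$ preserves $A$. If $gA\neq A$, then Lemma \ref{lem:sep} gives a fixed point $x$ of $h$ separating the $h$-lines $A$ and $gA$. These lines give different vertices of $T_x$, so $G$ fixes no vertex. The orbifold group $G/\langle h\rangle$ then splits over a finite group relative to its boundary subgroups. This is impossible for a compact $2$-orbifold; see \cite[Section 5.1]{GL}.

So $A$ is the line of every peripheral subgroup. The orbit of a point of $A$ with trivial stabilizer gives a left order detecting their slopes.

\smallskip
\noindent\textbf{Case 2:} the base is planar and there is exactly one vertical torus, with group $P$. Here $h$, together with one non-fiber class from each horizontal torus, is a basis of $H_1(N;\R)$. We claim that $P$ has no line. Otherwise $h$ fixes a point $x$ of this line. The signed number of edges from a vertex $v$ of $T_x$ to $gv$ defines a homomorphism $G\to\Z$. It vanishes on $h$ and on the horizontal groups, so it is zero. But it is positive on any $p\in P$ with $px>x$, a contradiction.

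So no slope is prescribed on the vertical torus. Choose $\phi\colon G\to\R$ with $\phi(h)=1$ which has the prescribed slopes on the horizontal tori. The group $G$ is left-orderable since $b_1(N)>0$ \cite{BRW}. Order it by $\phi$, breaking ties with any left order.

\smallskip
\noindent\textbf{Case 3:} there are at least two vertical tori, or there is one and the base is not orientable. We detect the fiber slope on all vertical tori. This is the slope of the line for those which have one.

Choose $\phi\colon G\to\Z$ which vanishes on $h$ and on the horizontal groups, and is nonzero on each vertical group. For a planar base, we assign nonzero integers with sum zero to the vertical boundary curves. For a non-orientable base, we assign them nonzero even integers whose sum is $2$ modulo $4$, so that the one-sided generator gets an odd value.

The cover with group $\ker\phi$ then fibers over a noncompact orientable orbifold. The group of this orbifold is a free product of cyclic groups, and its closed boundary curves generate distinct free factors. So there is $\psi\colon\ker\phi\to\R$, with $\psi(h)=1$, which has the prescribed slope on every lift of a horizontal torus. Order $G$ by $\phi$, then by $\psi$, and then by any left order.
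\end{proof}

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:relative} and \ref{thm:thin}}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{thm:thin}]
Cut $N$ along its JSJ tori. They all separate, so the dual graph is a tree. By geometrization, each piece is hyperbolic or is a Seifert manifold with boundary. The action of the group of each piece is thin.

We assign a slope to each torus. If its group has a line, we take the slope of that line. Otherwise it is an interior torus, and its group translates a zigzag by Lemma \ref{lem:Z2}. The two adjacent pieces cannot both be Seifert, since by Lemma \ref{lem:fiber} they would have matching fibrations, contrary to minimality of the JSJ decomposition. If one of them is Seifert, we take the slope given by Proposition \ref{prop:seifert} for that piece. If neither is, we take any slope.

By Propositions \ref{prop:hyp} and \ref{prop:seifert}, the resulting multislope is order-detected on every piece. Repeated use of Theorem \ref{thm:glue} gives the required order.
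\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A closed manifold with a taut foliation is irreducible or is $S^2\times S^1$. If $b_1(M)>0$, then $\pi_1(M)$ is left-orderable by \cite{BRW}. If $M$ is Seifert, the result is known (\cite{BRW}, \cite{BC1}). In all other cases, Theorem \ref{thm:generic} provides a thin action and Theorem \ref{thm:thin} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:relative}]
Let $s$ be the slope of the suspension. If $b_1(N)\ge2$, then the group of every Dehn filling surjects onto $\Z$. A rational slope whose filling has a left-orderable quotient is order-detected \cite{BC2}. So all rational slopes, and hence all slopes, are order-detected. Assume now that $b_1(N)=1$.

Let $f$ be the circle homeomorphism suspended on $\partial N$. Since $\mathrm{Homeo}^+(S^1)$ is simple, $f$ is a product of $n\ge2$ orientation-preserving involutions. They define a Seifert manifold $X$ over a disk with $n$ cone points of order two. It carries a foliation transverse to the fibers, with boundary holonomy $f$, and $b_1(X)=1$. Gluing gives a closed manifold $M=N\cup X$ with a taut foliation $\F$.

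We may append six involutions with trivial product which generate a cocompact Fuchsian group. This adds a nonzero constant to the Euler numbers of the fillings of $X$, and so changes its rational longitude. Hence we may assume that the rational longitudes of $N$ and $X$ differ, so that $M$ is a rational homology sphere.

Let $P=\pi_1(\partial N)$. The leaves of $\F$ which cross the corresponding lift of $\partial N$ form a $P$-line of slope $s$. Let $x$ be the leaf through a chosen point of this lift. Choose independent $p_1,p_2\in P$ with $0<s(p_1)<s(p_2)$, spanning a cone as close as we like to the half-plane $\{s>0\}$. With the right sign of $s$, we have $x<p_1x<p_2x$.

These inequalities also hold for the leaf through the chosen point in any nearby foliation. By Theorem \ref{thm:generic}, we can take such a foliation with a thin action. As in Lemma \ref{lem:Z2}(1), the $p_2$-line through $x$ is a $\langle p_1,p_2\rangle$-line. It is the only one, by Lemma \ref{lem:sep} and (T1), so it is a $P$-line. Its slope $s'$ is nonnegative on $p_1$ and $p_2$, and is therefore close to $s$.

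By Theorem \ref{thm:thin}, applied to the action of $\pi_1(N)$, the slope $s'$ is order-detected. Since order-detected slopes form a closed set, so is $s$.
\end{proof}

\end{document}
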